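\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[A dimension-free density threshold]{A dimension-free density threshold for rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $\eps_0>0$ such that, for all $k$ and $n$, a set in $\R^n$ of finite $\HH^k$ measure and lower density at least $1-\eps_0$ almost everywhere is $k$-rectifiable. Thus the constants in the higher dimensional version of Besicovitch's $\frac12$-problem stay away from $1$. The earlier bounds, going back to Marstrand, Mattila, Chleb\'ik and Preiss, depend on $k$. We deduce this from a dimension-free Reifenberg flatness theorem for almost uniform measures, whose starting point is a finite scale form of an identity of Engelstein and Guill\'en-Mola in \cite{EG}.
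\end{abstract}

\maketitle

\section{Introduction}

This note concerns how dense a purely unrectifiable set can be when its dimension is large. Let $1\le k<n$ be integers and let $w_k$ be the volume of the unit ball of $\R^k$. The {\bf lower density} of a Radon measure $\mu$ in $\R^n$ is
$$
\Theta_*(\mu,x)=\liminf_{r\to0}\frac{\mu(B(x,r))}{w_kr^k}.
$$
The {\bf Besicovitch constant} $\sigma(k,n)$ is the infimum of those $\sigma$ for which every Borel set $E\subset\R^n$ with $\HH^k(E)<\infty$ and $\Theta_*(\HH^k|_E,x)\ge\sigma$ at $\HH^k$-a.e.\ $x\in E$ is $k$-rectifiable.

For $k=1$ the subject goes back to Besicovitch \cite{Bes}, who proved $\sigma(1,2)\le\frac34$ and conjectured that the true value is $\frac12$. Preiss and Ti\v ser \cite{PT} lowered the bound to $(2+\sqrt{46})/12$, and De Lellis, Glaudo, Massaccesi and Vittone \cite{DGMV} lowered it to $\frac7{10}$. These proofs rest on the rectifiability of continua of finite length, which has no counterpart for $k\ge2$.

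In higher dimensions the results are qualitative. Marstrand \cite{Mar} (for $k=2$, $n=3$) and Mattila \cite{Mat75} proved that sets of density one are rectifiable, and Chleb\'ik showed that $\sup_n\sigma(k,n)<1$ for each fixed $k$, see \cite[Chapter 17]{Mat95}. The inequality $\sigma(k,n)<1$ also follows from the theorem of Preiss \cite{Pre} that a measure is rectifiable when the ratio of its lower and upper densities is close enough to $1$, depending on $k$ and $n$. We refer to \cite{DeL} for an exposition, including the extension of Besicovitch's conjecture to all $k$, to \cite{Pig} for a recent approach to Preiss's theorem, and to \cite{Cap} for unrectifiable examples with large lower density. To our knowledge, none of this work excludes that $\sigma(k,n)$ approaches $1$ as $k$ grows. So the following basic case of the higher dimensional problem has remained open.

\begin{question}\label{q}
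Is there one number $\sigma<1$ such that $\sigma(k,n)\le\sigma$ for all $k$ and $n$?
\end{question}

There are reasons for doubt. The constant in Preiss's theorem does degenerate as $n\to\infty$, already for $k=2$, see \cite{Pre,DeL}. Moreover, a hole of radius $r/2$ changes the measure of a $k$-dimensional disc of radius $r$ only by the fraction $2^{-k}$, so a fixed density bound cannot detect holes at their own scale.

Nevertheless, the answer is yes. The main step concerns the measures which appear as blow-ups. For a measure $m$ in $\R^n$ we write
$$
K_t(x)=(2\pi t)^{-k/2}e^{-|x|^2/2t},\qquad F_m(z,t)=\int K_t(z-y)\,dm(y).
$$
For $0<\eps<\frac12$, we call a nonzero Radon measure $\nu$ {\bf $\eps$-almost uniform} if, for all $t>0$,
\begin{equation}\label{e:au}
F_\nu(z,t)\le1\ \text{ for } z\in\R^n,\qquad F_\nu(x,t)\ge1-\eps\ \text{ for } x\in\supp\nu.
\end{equation}
Integrating in the radius shows that \eqref{e:au} holds if $\nu(B(z,r))\le w_kr^k$ for all balls, and $\nu(B(x,r))\ge(1-\eps)w_kr^k$ for the balls centered on the support.

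\begin{theorem}[Dimension-Free Flatness]\label{t:flat}
For every $\eta>0$ there is $\eps>0$, depending only on $\eta$, with the following property. Let $\nu$ be $\eps$-almost uniform, $\Sigma=\supp\nu$, $x\in\Sigma$ and $r>0$. Then there is a $k$-plane $V$ through $x$ such that
\begin{equation}\label{e:reif}
\sup_{y\in\Sigma\cap B(x,r)}\dist(y,V)\le\eta r\quad\text{and}\quad\sup_{w\in V\cap B(x,r)}\dist(w,\Sigma)\le\eta r.
\end{equation}
\end{theorem}

The proof occupies Section \ref{s:flat}. It starts from an idea of Engelstein and Guill\'en-Mola \cite{EG}, who build on the moment computations of Kowalski and Preiss \cite{KP}. For a locally uniform measure they sum a second order relation over the tangent directions, and find that the mean curvature at one point controls the integral of the squared distance to the tangent plane. What matters to us is that their relation is an exact equality with a nonnegative integrand, so nothing is lost as the dimension grows. Our supports have no tangent planes, and we replace the sum over tangent directions by an average against $\nu$ at a second scale. The result is Lemma \ref{l:key}. We use it once to produce approximating planes, and again to show that a hole would propagate to all smaller scales at an impossible rate.

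To state the consequence for rectifiability, define the {\bf uncentered upper density}
$$
\overline\Theta(\mu,x)=\limsup_{r\to0}\ \sup_{|z-x|<r}\frac{\mu(B(z,r))}{w_kr^k}.
$$

\begin{theorem}[Dimension-Free Threshold]\label{t:rect}
There is an absolute constant $\eps_0>0$ such that, for all $1\le k<n$, every Radon measure $\mu$ in $\R^n$ satisfying
$$
0<(1-\eps_0)\,\overline\Theta(\mu,x)\le\Theta_*(\mu,x)<\infty\quad\text{for $\mu$-a.e.\ }x
$$
is $k$-rectifiable. In particular, $\sigma(k,n)\le1-\eps_0$ for all $k$ and $n$.
\end{theorem}

This answers Question \ref{q}, and we derive it from Theorem \ref{t:flat} in Section \ref{s:rect}. Our argument gives no numerical value for $\eps_0$, and does not address whether the best threshold is $\frac12$.

\section{Proof of Theorem \ref{t:rect}: Dimension-free threshold}\label{s:rect}

In this section we take Theorem \ref{t:flat} for granted. The deduction is a stopped version of the construction of Reifenberg \cite{Rei}. We only need continuous maps, and this keeps the required flatness independent of the dimension.

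\begin{proof}[Proof of Theorem \ref{t:rect}]
If $\HH^k(E)<\infty$, then $\overline\Theta(\HH^k|_E,x)\le1$ for a.e.\ $x\in E$, by the upper convex density theorem \cite[Theorem 2.3]{Fal}. So the last assertion follows from the first.

Put $\eta=10^{-3}$ and let $2\eps_0$ be the number given by Theorem \ref{t:flat} for $\eta/4$. Suppose that $\mu$ is not rectifiable. Its densities are positive and finite, so there is a compact, purely $k$-unrectifiable set $A$ with $\mu(A)>0$ and $\HH^k(A)<\infty$. After shrinking $A$ and multiplying $\mu$ by a constant, we may assume that $A=\supp(\mu|_A)$ and that, for all $r$ below a fixed radius,
\begin{equation}\label{e:egorov}
\mu(A\cap B(z,r))\le w_kr^k\ \ (z\in\R^n),\qquad\mu(B(x,r))\ge(1-2\eps_0)w_kr^k\ \ (x\in A).
\end{equation}

Let $x$ be a $\mu$-density point of $A$. Along a subsequence of any sequence $r\to0$, the measures $r^{-k}\mu(x+r\,\cdot)$ and $r^{-k}\mu|_A(x+r\,\cdot)$ converge to the same limit $\nu$. By \eqref{e:egorov}, $\nu$ is $2\eps_0$-almost uniform and $(A-x)/r\to\supp\nu$ locally in the Hausdorff distance. Theorem \ref{t:flat} therefore shows that, for all small $r$, \eqref{e:reif} holds with $A$ in place of $\Sigma$ and some plane $V_{x,r}\ni x$. Choose a compact set $A'\subset A$ of positive measure on which ``small'' is uniform, and assume that $0\in A'$ is a $\mu$-density point of $A'$.

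Fix a small $r$, and let $D=V_{0,r}\cap\overline B(0,r/2)$ and $r_i=2^{-i}\eta r$. On the set
$$
Z_i=\{z:\dist(z,A)\le r_i,\ \dist(z,A')\le20r_i\},
$$
let $\Psi_i(z)$ be the barycenter of the measure $(2r_i-|y-z|)_+\,d\mu|_A(y)$. Then $\Psi_i$ is continuous and $|\Psi_i(z)-z|\le2r_i$. This measure lives in a ball $B(x,23r_i)$ with $x\in A'$, so the two inequalities in \eqref{e:reif} give
$$
\dist(\Psi_i(z),A)\le46\eta r_i\le r_{i+1}.
$$
Take a continuous $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,15]$ and to $0$ on $[20,\infty)$. Define $f_i:D\to\R^n$ by $f_0=\mathrm{id}$ and
$$
f_{i+1}=f_i+\chi\big(\dist(f_i,A')/r_i\big)\,(\Psi_i\circ f_i-f_i),
$$
where the last term is read as $0$ when the cutoff vanishes.

Fix a point of $D$. As long as the previous cutoffs equal $1$, we have $\dist(f_i,A)\le r_i$. If $i$ is the first index at which the cutoff is less than $1$, then
$$
\dist(f_{i+1},A)\le3r_i,\qquad\dist(f_{i+1},A')\ge13r_i=26r_{i+1},
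$$
and the point never moves again. Hence the $f_i$ are well defined and continuous. They converge uniformly to a map $f$ with $|f-\mathrm{id}|\le4\eta r$ and
$$
f(D)\subset A\cup N,\qquad N=\{z\in B(0,r):0<4\dist(z,A)\le\dist(z,A')\}.
$$

If $z\in N$ and $y\in A$ is closest to $z$, then $z\in B(y,\frac12\dist(y,A'))\subset B(0,2r)\setminus A'$. By \eqref{e:egorov} and the $5r$-covering lemma,
$$
\HH^k_\infty(N)\le C_k\,\mu(B(0,2r)\setminus A')=o(r^k).
$$
Let $\pi$ be the orthogonal projection onto a $k$-dimensional subspace $W$ close to $V_{0,r}$. By degree theory, $\pi(f(D))\supset W\cap B(0,r/4)$. So, if $r$ is small enough, $\HH^k(\pi(A))>0$ for an open set of subspaces $W$. But almost every projection of a purely unrectifiable set of finite measure is null, by the Besicovitch--Federer theorem \cite[Theorem 18.1]{Mat95}. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t:flat}: Dimension-free flatness}\label{s:flat}

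From now on $\nu$ is $\eps$-almost uniform, $\Sigma=\supp\nu$, $F=F_\nu$, and
$$
d\PP_{z,t}(y)=K_t(z-y)\,d\nu(y).
$$
This measure has mass $F(z,t)\le1$. We refer to $t$ as time. Condition \eqref{e:au} is invariant under the rescalings $\nu\mapsto r^{-k}\nu(x+r\,\cdot)$.

\begin{lemma}[Key equality]\label{l:key}
Let $s,t>0$, $\theta=s/(s+t)$ and $\tau=st/(s+t)$. For all measures $m,m'$ and all $z\in\R^n$,
\begin{equation}\label{e:key0}
\int K_s(z-y)F_{m'}(y,t)\,dm(y)=\int K_{s+t}(z-x)F_m\big(z+\theta(x-z),\tau\big)\,dm'(x).
\end{equation}
In particular,
\begin{equation}\label{e:key}
F(z,s+t)-\int F(y,t)\,d\PP_{z,s}(y)=\int\Big[1-F\big(z+\theta(x-z),\tau\big)\Big]\,d\PP_{z,s+t}(x).
\end{equation}
\end{lemma}

\begin{proof}
Completing the square gives
$$
K_s(z-y)K_t(y-x)=K_{s+t}(z-x)K_\tau\big(y-z-\theta(x-z)\big).
$$
Now integrate in $x$ and $y$.
\end{proof}

Let us indicate the link with \cite{EG}; it is not needed in the proofs. If $\nu$ were uniform and smooth near $z$, the left side of \eqref{e:key} would vanish. To first order as $s\to0$, the bracket would be
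$$
\frac{s}{2t^2}\big(|(x-z)^\perp|^2-t\,\vec H\cdot(x-z)\big),
$$
where $\vec H$ is the trace of the second fundamental form at $z$. So we would recover \cite[Lemma 3.1]{EG}, averaged over the radius. In our setting the bracket is nonnegative, and it takes over the role of the squared height.

We record some consequences. By \eqref{e:key0},
\begin{equation}\label{e:dom}
F_m\Big(\cdot,\frac{st}{s+t}\Big)\le M\quad\Longrightarrow\quad\int K_s(z-y)F_{m'}(y,t)\,dm(y)\le MF_{m'}(z,s+t).
\end{equation}
This applies with $M=1$ to $m=\nu$, and to $m=\HH^k|_V$ for any $k$-plane $V$. Taking $m=m'=\nu$ gives
\begin{equation}\label{e:mon}
F(z,t')\ge(1-\eps)F(z,t)\quad\text{for }t'\ge t.
\end{equation}
We shall also use the formula
\begin{equation}\label{e:lap}
\int e^{\xi\cdot(y-z)}K_t(z-y)\,dm(y)=e^{t|\xi|^2/2}F_m(z+t\xi,t).
\end{equation}
If $0<F_m(\cdot,t)\le1$, then Jensen's inequality in \eqref{e:lap}, with $\xi=\nabla\log F_m(z,t)$, gives $t|\nabla\log F_m|^2\le-2\log F_m$. This is Hamilton's estimate \cite{Ham}, and it says that
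\begin{equation}\label{e:lip}
\sqrt{-2t\log F_m(\cdot,t)}\ \text{ is $1$-Lipschitz.}
\end{equation}

Most of our statements are about a sequence of $\eps_j$-almost uniform measures with $\eps_j\to0$, and we suppress the index $j$. \emph{The dimensions $k,n$, and all points, planes and sets, may depend on $j$. Constants do not, nor do times unless we say so.} We never take a limit of the measures themselves. We say that a quantity tends to $0$ at {\bf most} points if it does so in measure, that is, uniformly outside a set of measure $o(1)$. A statement valid for all sequences of points is automatically uniform, so it can be applied at most points.

For a $k$-plane $V$, let $\pi$ be the orthogonal projection onto $V$ and let $L_V$ be its linear part. Suppose that $\nu'\le\nu$ is carried by the $h$-neighborhood of $V$, and put
$$
f=F_{\pi_\#\nu'}\quad\text{on }V\times(0,\infty).
$$
Then $f$ solves the heat equation, so $f(w,s+t)$ is the mean of $f(w+\sqrt s\,L_Vg,t)$. Here and below $g$ is a standard Gaussian vector in $\R^n$. By Pythagoras' theorem and $F\le1$,
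\begin{equation}\label{e:proj}
f(\cdot,t)\le e^{h^2/2t},\qquad\big|F_{\nu'}(z,t)-e^{-\dist(z,V)^2/2t}f(\pi z,t)\big|\le\frac h{\sqrt t}\,e^{h^2/2t}
\end{equation}
for all $z\in\R^n$. Unless stated otherwise, $\nu'$ is the restriction of $\nu$ to this neighborhood. We measure flatness by
$$
\beta(z,t,V)=\int\min\{1,\dist(y,V)\}\,d\PP_{z,t}(y),\qquad\beta(z,V)=\sum_{t=1}^\infty2^{-t}\beta(z,t,V),
$$
and we say that $V$ {\bf fits} at $z$ if $\beta(z,V)\to0$.

\begin{lemma}\label{l:fit}
The following hold.
\begin{enumerate}
\item[(a)] If $\beta(z,s,V)\to0$, then $\beta(z,t,V)\to0$ locally uniformly in $t\in(0,s)$. If also $z\in\Sigma$, then $\dist(z,V)\to0$.
\item[(b)] If $V$ fits at $z$, then it fits at any $z'$ with $|z'-z|$ bounded, and at $\PP_{z,t}$-most points for each $t$.
\item[(c)] Let $V$ fit at $y\in\Sigma$. Then $F(y+\sqrt t\,L_Vg,1)\to1$ in probability for each $t$. Another $k$-plane $V'$ fits at $y$ if and only if $\dist(y,V')\to0$ and $\|L_V-L_{V'}\|_\HS\to0$, in the Hilbert--Schmidt norm.
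\end{enumerate}
\end{lemma}

\begin{lemma}[Filling]\label{l:fill}
Let $A\subset\Sigma$ satisfy $\liminf\PP_{z,t}(A)>0$ and $\sup_{y\in A}\beta(y,V)\to0$. Then $\dist(z,V)$ is bounded, $V$ fits at $z$, and $F(\pi z,T)\to1$ locally uniformly in $T>t$. In particular, this holds if $V$ fits at $z$ and $\liminf F(z,t)>0$.
\end{lemma}

\begin{lemma}[Existence of planes]\label{l:plane}
If $z\in\R^n$ and $\liminf F(z,t)>0$ for some $t$, then some $k$-plane fits at $z$.
\end{lemma}

These lemmas are proved in the subsections below. Observe that if $V$ fits at $z$ and $d=\dist(z,V)$ is bounded, we can let $h\to0$ so slowly that $F_{\nu-\nu'}(z,t)$ and $F_{\nu-\nu'}(\pi z,t)$ tend to $0$ locally uniformly in $t$. By \eqref{e:proj} we then have, locally uniformly in $t$,
\begin{equation}\label{e:split}
F(z,t)=e^{-d^2/2t}F(\pi z,t)+o(1),\qquad F(\pi z,t)=f(\pi z,t)+o(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:flat}]
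Consider the open sets
$$
S_t=\{z\in\R^n:F(z,t/2)<\tfrac1{10},\ F(z,2t)>\tfrac9{10}\}.
$$
For large $k$, the center of a round hole in a $k$-plane belongs to one of them. In the first three steps we show that they are all empty when $\eps$ is below an absolute constant.

\smallskip
\emph{Step 1. If $\eps$ is small, then for each $p\in S_8$ there are a $k$-plane $V$ and a time $s\in I:=\frac12\mathbb Z\cap[3,15]$ such that}
\begin{equation}\label{e:step1}
\int_{V\cap S_1\cap B(p,100\sqrt k)}K_s(p-w)\,d\HH^k(w)>\frac12.
\end{equation}

Take a sequence of counterexamples with $\eps\to0$. By Lemmas \ref{l:plane} and \ref{l:fill}, a plane $V$ at bounded distance $d$ from $p$ fits at $p$ and at $\pi p$. By \eqref{e:split}, $e^{-d^2/32}\ge0.9-o(1)$, and
$$
F(\pi p,16)\ge0.9-o(1),\qquad F(\pi p,4)\le0.1\cdot0.9^{-4}+o(1)<0.2.
$$
Pass to a subsequence along which $F(\pi p,T)$ converges for all rational $T$, and let $t_*$ be the infimum of those $T$ for which the limit is positive. Lemma \ref{l:fill} gives $F(\pi p,T)\to1$ for $T>t_*$, so $4\le t_*\le16$.

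Choose $s\in I$ with $|t_*-1-s|\le\frac14$, so that $s+\frac12<t_*<s+2$, and let $w=\pi p+\sqrt s\,L_Vg$. By \eqref{e:dom}, the mean of $F(w,\frac12)$ is at most $F(\pi p,s+\frac12)\to0$. By \eqref{e:proj}, the mean of $F(w,2)$ is at least $f(\pi p,s+2)-o(1)\to1$. Hence $w\in S_1$ with probability $1-o(1)$. Also, $|w-p|<100\sqrt k$ with probability at least $0.99$, by Chebyshev's inequality. So the integral in \eqref{e:step1} is at least
$$
0.99\,e^{-d^2/6}-o(1)\ge0.99\cdot0.9^{16/3}-o(1)>\tfrac12,
$$
a contradiction.

\smallskip
\emph{Step 2. Let $m$ be carried by $S_8$, with $F_m\le1$ on $\R^n\times[1,24]$. If $\eps$ is small and $F(z,5)\ge\frac1{400}$, then $F_m(z,T)\le\frac1{100}$ for all $T\in[3,18]$.}

Again take a sequence of counterexamples, now with $T$ depending on $j$, and put $dQ(p)=K_T(z-p)\,dm(p)$. Let $V$ fit at $z$, and choose $h$ as in \eqref{e:split}. By \eqref{e:dom},
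$$
\int F_{\nu-\nu'}(p,16)\,dQ(p)\le F_{\nu-\nu'}(z,T+16)\to0.
$$
So $F_{\nu'}(p,16)\ge0.89$ for $Q$-most $p$. For these $p$, \eqref{e:proj} gives first $e^{-\dist(p,V)^2/32}\ge0.88$ and then, since $F(p,4)<0.1$, the bound $f(\pi p,4)\le\frac14$.

Let $M=e^{h^2/4}$, and consider the nonnegative measure $\omega=(M-f(\cdot,2))\HH^k|_V$. For the same points $p$,
$$
F_\omega(p,2)=e^{-\dist(p,V)^2/4}\big(M-f(\pi p,4)\big)\ge\tfrac34\cdot0.88^8.
$$
On the other hand, $T+4\ge7$, so \eqref{e:dom}, \eqref{e:split} and Lemma \ref{l:fill} give
$$
\int F_\omega(p,2)\,dQ(p)\le F_\omega(z,T+2)\le M-f(\pi z,T+4)\to0.
$$
Hence the mass $F_m(z,T)$ of $Q$ tends to $0$, a contradiction.

\smallskip
\emph{Step 3. If $\eps$ is small, then $S_t=\emptyset$ for all $t$.}

Here $\nu$ is a single measure, to which Steps 1 and 2 apply. Let $m$ be a finite measure as in Step 2. A pair $(V,s)$ satisfying \eqref{e:step1} at $p$ does so near $p$, so there is a Borel choice $(V_p,s_p)$. Define
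$$
m'=\int K_{s_p}(p-\cdot)\,\HH^k|_{V_p\cap S_1\cap B(p,100\sqrt k)}\,dm(p).
$$
This measure is carried by $S_1$ and has at least half the mass of $m$. The set $I$ has $25$ elements, so for $0<T\le3$ we get from \eqref{e:dom}
\begin{equation}\label{e:25}
F_{m'}(z,T)\le\sum_{s\in I}F_m(z,s+T)\le25.
\end{equation}
We claim that in fact $F_{m'}(z,T)\le\frac14$. If $F(z,5)\ge\frac1{400}$, this follows from \eqref{e:25} and Step 2. Otherwise, \eqref{e:dom}, \eqref{e:25} and \eqref{e:mon} give
$$
\tfrac9{10}F_{m'}(z,T)\le\int K_T(z-w)F(w,2)\,dm'(w)\le25F(z,T+2)\le50F(z,5)\le\tfrac18.
$$

Now suppose that some $S_t$ is not empty. After rescaling, there is $p_0\in S_8$. Start with $m_0=\delta_{p_0}$ and repeat the construction at the scales $t_i=8^{1-i}$. We obtain measures $m_i$ carried by $S_{t_i}$, of mass at least $2^{-i}$, such that $F_{m_i}\le4^{-i}$ on $\R^n\times[t_i/8,3t_i]$. Since $\sum\sqrt{t_i}<\infty$, they all live in one ball. So there is $c_k>0$ such that, for large $i$,
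$$
c_k2^{-i}\le\int K_1(p_0-p)F(p,2t_i)\,dm_i(p)\le4^{-i}F(p_0,1+2t_i)\le4^{-i},
$$
where we used \eqref{e:dom} once more. This fails as $i\to\infty$.

\smallskip
\emph{Step 4. Conclusion.}

Let $\eps$ be small and $F(z,4t)>0.9$. By Step 3, $F(z,t)\ge0.1$. Then there is $z'$ with
$$
|z'-z|\le3\sqrt t\quad\text{and}\quad F(z',2t)>0.9.
$$
Indeed, we may take $t=1$, and along any sequence with $\eps\to0$ the point $z'=\pi z$ eventually works, by Lemmas \ref{l:plane} and \ref{l:fill} and \eqref{e:split}. Iterating produces a convergent sequence of points. Its limit is in $\Sigma$, because $F(\cdot,T)\to0$ locally uniformly off $\Sigma$ as $T\to0$. Summing the steps,
\begin{equation}\label{e:nohole}
F(z,T)>0.9\quad\Longrightarrow\quad\dist(z,\Sigma)\le6\sqrt T.
\end{equation}

Finally, take a sequence of counterexamples to the theorem with $\eps\to0$ and $r=1$. By Lemmas \ref{l:plane} and \ref{l:fit}, some plane $V\ni x$ fits at every point of $B(x,1)$, and $\dist(y,V)\to0$ for any $y\in\Sigma\cap B(x,1)$. If $w\in V\cap B(x,1)$, then $\liminf F(w,t)>0$ for every $t$, by \eqref{e:lip}. Lemma \ref{l:fill} gives $F(w,T)\to1$ for every $T$, and so $\dist(w,\Sigma)\to0$ by \eqref{e:nohole}. Thus \eqref{e:reif} eventually holds, a contradiction.
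\end{proof}

\subsection{Proof of the properties of fitting planes: Lemmas \ref{l:fit} and \ref{l:fill}}

\begin{proof}[Proof of Lemma \ref{l:fit}]
By \eqref{e:dom}, with $m=\nu$ and $m'=\min\{1,\dist(\cdot,V)\}\,\nu$,
\begin{equation}\label{e:beta}
\int\beta(y,t',V)\,d\PP_{z,t}(y)\le\beta(z,t+t',V).
\end{equation}

(a) If $z\in\Sigma$ and $h\to0$ slowly, then $F_{\nu'}(z,s)\to1$, and \eqref{e:proj} forces $\dist(z,V)\to0$. This remains true when $s$ varies in a compact subset of $(0,\infty)$. The first assertion follows from this and \eqref{e:beta} with $t'=s-t$.

(b) We have $K_t(z'-y)^2=e^{|z-z'|^2/t}K_t(z-y)K_t(2z'-z-y)$. So the Cauchy--Schwarz inequality gives $\beta(z',t,V)^2\le e^{|z-z'|^2/t}\beta(z,t,V)$. The second assertion follows from (a) and \eqref{e:beta}.

(c) Suppose that $V$ and $V'$ both fit at $y$; we allow $V'=V$. Both are at distance $o(1)$ from $y$. Let $\nu'$ be the restriction of $\nu$ to the points within $h$ of both planes, with $h\to0$ so slowly that $F_{\nu'}(y,t+1)\to1$. By \eqref{e:proj} for $V$ and the heat equation, $F_{\nu'}(y+\sqrt t\,L_Vg,1)$ has mean $1-o(1)$. So it tends to $1$ in probability, which proves the first assertion.

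By \eqref{e:proj} for $V'$, it follows that $|(1-L_{V'})L_Vg|\to0$ in probability. This vector is Gaussian, so its second moment $\|(1-L_{V'})L_V\|_\HS^2$ tends to $0$ too, by the Paley--Zygmund inequality. As the ranks agree, this moment equals $\frac12\|L_V-L_{V'}\|_\HS^2$.

Conversely, \eqref{e:lap} gives $\int(e\cdot(x-y))^2\,d\PP_{y,t}(x)\le Ct$ for unit vectors $e$. Therefore
$$
\int|(L_V-L_{V'})(x-y)|^2\,d\PP_{y,t}(x)\le Ct\,\|L_V-L_{V'}\|_\HS^2,
$$
and the remaining implication follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:fill}]
Let $\PP_{z,t}(A)\ge a>0$, fix $T>t$, and write $T=t+3s$. By Lemma \ref{l:fit}(a), we can let $h\to0$ so slowly that $A$ lies in the $h$-neighborhood of $V$ and $F_{\nu'}(y,3s)\to1$ uniformly on $A$. Since $F_{\nu'}(z,t)\ge a$, \eqref{e:proj} shows that $\dist(z,V)$ is bounded.

Put $M=e^{h^2/2s}$ and $u=1-f/M$. On $V\times[s,\infty)$, $u$ solves the heat equation and takes values in $[0,1]$. Moreover $u(\pi y,3s)\to0$ uniformly on $A$. Let $Q$ be the distribution of $\pi y+\sqrt s\,L_Vg$ when $y$ has distribution $\PP_{z,t}|_A$. Then $Q$ has mass at least $a$, and $\int u(\cdot,2s)\,dQ\to0$. By \eqref{e:dom}, its density at $w\in V$ is at most
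$$
M\int K_t(z-y)K_s(y-w)\,d\nu(y)\le MK_{t+s}(z-w)\le MK_{t+s}(\pi z-w).
$$
So $u(\cdot,2s)\to0$ on a set of measure at least $a/2$ for the Gaussian probability measure $\gamma=K_{t+s}(\pi z-\cdot)\HH^k|_V$.

Unless $u(\cdot,2s)$ vanishes identically, \eqref{e:lip} with $m=u(\cdot,s)\HH^k|_V$ shows that $\sqrt{-2s\log u(\cdot,2s)}$ is $1$-Lipschitz. By the Gaussian Poincar\'e inequality, its variance for $\gamma$ is at most $t+s$. It tends to infinity on a set of measure at least $a/2$, so it tends to infinity in measure. Hence
$$
u(\pi z,T)=\int u(\cdot,2s)\,d\gamma\to0.
$$
Thus $F_{\nu'}(\pi z,T)\to1$. Since $F\le1$, this gives both $F(\pi z,T)\to1$ and $\beta(\pi z,T,V)\to0$, for every $T>t$. By Lemma \ref{l:fit}, $V$ fits at $\pi z$ and at $z$. Local uniformity follows from \eqref{e:mon}, and the last sentence of the lemma follows from Lemma \ref{l:fit}(b).
\end{proof}

\subsection{Proof of the existence of planes: Lemma \ref{l:plane}}

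We need a notation for several points at once. Take $z=0$. Let $v=(v_1,\dots,v_N)$ be linearly independent vectors in $\ell^2$, not depending on $j$, with Gram matrix $\Gamma$. Define a measure on $\Sigma^N$ by
$$
d\PP_v=\det(2\pi\Gamma)^{-k/2}\exp\Big(-\frac12\sum_{i,l}(\Gamma^{-1})_{il}\,y_i\cdot y_l\Big)\,d\nu(y_1)\cdots d\nu(y_N).
$$
Suppose that $v_{N+1}=\sum c_iv_i+u$, where $u$ is orthogonal to $v_1,\dots,v_N$ and $|u|^2=\tau>0$. Then
\begin{equation}\label{e:extend}
d\PP_{(v,v_{N+1})}=K_\tau\Big(y_{N+1}-\sum c_iy_i\Big)\,d\nu(y_{N+1})\,d\PP_v.
\end{equation}
Since $F\le1$ and the order of the vectors is irrelevant, $\PP_v$ has mass at most $1$, and
\begin{equation}\label{e:marg}
\text{the marginal of $\PP_v$ on a subfamily $v'$ is at most $\PP_{v'}$.}
\end{equation}

The next lemma gives planes at most points. Its proof is postponed to Section \ref{s:typ}.

\begin{lemma}[Planes at most points]\label{l:typ}
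Let $z\in\Sigma$ and $T,s>0$. Then $\inf_V\beta(y,s,V)\to0$ for $\PP_{z,T}$-most $y$, where the infimum is over $k$-planes.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:plane}]
It suffices to prove the lemma under the additional assumption
\begin{equation}\label{e:H}
\inf_V\beta(y,V)\to0\quad\text{for $\PP_{z,T}$-most $y$, for every $T$.}
\end{equation}
Indeed, \eqref{e:H} holds for $z\in\Sigma$ by Lemmas \ref{l:typ} and \ref{l:fit}(a). So every sequence of points of $\Sigma$ will have a fitting plane, and this gives \eqref{e:H} for all $z\in\R^n$.

Let $z=0$ and $F(0,t)\ge a>0$. By \eqref{e:H} and Lemma \ref{l:fit}, there is a Borel choice of planes $V(y)=y+\ran L(y)$ which fit at $\PP_{0,T}$-most $y$ for every $T$; one just minimizes $\beta(y,\cdot)$ among planes through $y$, up to an error $1/j$. Consider the measure on triples
$$
d\Lambda_t=K_t(y)\,K_2(x+x'-2y)\,K_{t+1/2}\Big(\frac{x-x'}2\Big)\,d\nu(y)\,d\nu(x)\,d\nu(x').
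$$
It equals $\PP_v$ for $v=(e,\,e+u+u_1,\,e-u+u_2)$, where $e,u,u_1,u_2$ are orthogonal with squared lengths $t,t,1,1$. The last two vectors of $v$ are orthogonal. So, by \eqref{e:marg}, the $(x,x')$-marginal of $\Lambda_t$ is at most $\PP_{0,2t+1}\otimes\PP_{0,2t+1}$. Likewise the $(y,x)$-marginal is at most $d\PP_{y,t+1}(x)\,d\PP_{0,t}(y)$, and the same holds for $(y,x')$.

For $w\in\R^n$ we have
$$
K_1(x-y-w)K_1(x'-y+w)=K_2(x+x'-2y)\,K_{1/2}\Big(w-\frac{x-x'}2\Big).
$$
Average over $w=\sqrt t\,L(y)g$ and use \eqref{e:dom} for the plane $\ran L(y)$. This shows that the density of the $y$-marginal of $\Lambda_t$ with respect to $\PP_{0,t}$ is at least the mean of $F(y+w,1)F(y-w,1)$. By Lemma \ref{l:fit}(c), this marginal is therefore $\PP_{0,t}$ up to $o(1)$ in total variation.

By Lemma \ref{l:fit}(b), for $\Lambda_t$-most triples $V(y)$ fits at $x$ and at $x'$. So do $V(x)$ and $V(x')$, respectively. Hence $\|L(x)-L(x')\|_\HS\to0$ for most triples, by Lemma \ref{l:fit}(c). Put $T=2t+1$. The bound on the $(x,x')$-marginal and Fubini's theorem give a rank $k$ projection $L_0$ and a set $A_0$ with $\PP_{0,T}(A_0)\ge a/2$, on which $\|L(x)-L_0\|_\HS\to0$ uniformly.

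Now use $\Lambda_T$, restricted to $y\in A_0$, which has mass at least $a/2-o(1)$. For most of these triples, the plane $y+\ran L_0$ fits at $y$, hence at $x$ and $x'$. It is then at distance $o(1)$ from $x'$, so $x'+\ran L_0$ fits at $x$. By Fubini's theorem again, there is a single $x'$ such that $V=x'+\ran L_0$ fits uniformly on a set $A\subset\Sigma$ with $\PP_{0,2T+1}(A)\ge a/4$. By Lemma \ref{l:fill}, $V$ fits at $0$.
\end{proof}

\subsection{Proof of planes at most points: Lemma \ref{l:typ}}\label{s:typ}

We collect all the Gaussian moments of $\nu$, which are the basic tool of \cite{Pre}, into one vector. Let $\FF$ be the real Fock space, that is, the Hilbert space of power series in $\zeta\in\R^n$ with orthonormal basis $\zeta^\alpha/\sqrt{\alpha!}$. It satisfies $\langle e^{\xi\cdot\zeta},\varphi\rangle=\varphi(\xi)$. For a symmetric matrix $q$, the function $e^{q\zeta\cdot\zeta/2}$ lies in $\FF$ exactly when $\|q\|<1$, and then
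$$
G_q=\det(1-q^2)^{1/4}\,e^{q\zeta\cdot\zeta/2}
$$
is a unit vector. More generally, summing the series in one variable gives, for commuting $q$ and $q'$,
\begin{equation}\label{e:GG}
\langle G_q,G_{q'}\rangle=\det(1-q^2)^{1/4}\det(1-q'^2)^{1/4}\det(1-qq')^{-1/2}.
\end{equation}

We view $\FF\otimes\FF$ as a space of functions of $(\zeta,\zeta')\in\R^2\otimes\R^n$. The rotation of $\R^2$ by the angle $\phi$ acts on it by an orthogonal operator $U_\phi$. The average $P$ of these operators is the orthogonal projection onto the invariant functions. We need the following lemma, proved in Section \ref{s:stab}.

\begin{lemma}[Stability of Gaussians]\label{l:stab}
Let $\varphi\in\FF$ be a unit vector with $\|(1-P)(\varphi\otimes\varphi)\|\le\delta\le\frac14$. Then $\varphi$ is within $2\delta$ of $G_q$ or $-G_q$ for some $q$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:typ}]
Take $z=0$. Given $0<\kappa<1$, define for $y\in\Sigma$ and $t>0$
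$$
\psi_{y,t}=(1-\kappa^2)^{k/4}\int e^{\sqrt{\kappa/t}\,(x-y)\cdot\zeta}\,d\PP_{y,t}(x)\in\FF.
$$
The integral converges in norm because $\kappa<1$. By \eqref{e:lap},
\begin{equation}\label{e:psi}
\langle\psi_{y,t},\psi_{y,t'}\rangle=\int F\big(y+\kappa\sqrt{t'/t}\,(x-y),\,t'\big)\,d\PP_{y,t/(1-\kappa^2)}(x).
\end{equation}
This is always at most $1$, and it is at least $(1-\eps)^2$ when $t'=t/\kappa^2$. So, uniformly in $y$ and $t$,
\begin{equation}\label{e:close}
\|\psi_{y,t}\|\to1,\qquad\|\psi_{y,t}-\psi_{y,t/\kappa^2}\|\to0.
\end{equation}

We claim that for all $\theta,\rho>0$ there is $\tau$ such that, uniformly in $y\in\Sigma$,
\begin{equation}\label{e:dil}
\int F\big(y+\theta(x-y),\tau\big)\,d\PP_{y,\rho}(x)\to1.
\end{equation}
For $\theta<1$ this is the key equality \eqref{e:key}, whose left side is at most $2\eps$ at points of $\Sigma$. For $\theta=1$ it is clear. For $\theta>1$, take $\kappa=1/\theta$, $t=(1-\kappa^2)\rho$ and $t'=t/\kappa^4$ in \eqref{e:psi}, and use \eqref{e:close} twice.

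\smallskip
\emph{Step 1. From dilations to linear combinations.}

Call a family $v$ \emph{full} if the mass of $\PP_v$ tends to $1$. Subfamilies of full families are full, by \eqref{e:marg}. If $v$ is full, call $a=\sum c_iv_i$ \emph{admissible} for $v$ if, for some $\tau$,
$$
F\Big(\sum c_iy_i,\tau\Big)\to1\quad\text{in $\PP_v$-measure.}
$$
By \eqref{e:mon} this then holds for all larger $\tau$. By \eqref{e:extend}, it means that $v$ stays full when we adjoin $a+u$, for some nonzero $u$ orthogonal to $v$. We have three rules.
\begin{enumerate}
\item[(i)] Each $v_i$ is admissible. A vector admissible for a subfamily of $v$ is admissible for $v$.
\item[(ii)] If $a$ is admissible for $v$, then its orthogonal projection onto the span of a subfamily $v'$ is admissible for $v'$.
\item[(iii)] For $\theta>0$, $\theta v_i$ is admissible. So is $v_i+\theta(v_l-v_i)$, if $v_l-v_i\perp v_i$.
\end{enumerate}
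Rule (i) follows from \eqref{e:au} and \eqref{e:marg}. For (ii), note that $(v',a+u)$ is a subfamily of the full family $(v,a+u)$. Rule (iii) follows from (i) and \eqref{e:dil}, used at $0\in\Sigma$ and at $y_i$.

Let $a$ be admissible. Adjoining $a+u$ and using (iii) and (ii), we see that its positive multiples are admissible. Next let $a$ and $b$ be admissible, with $a\cdot b>0$. Adjoin $a'=a+u$, and then $b'=\lambda b+u'$, where $\lambda=|a'|^2/(a\cdot b)$. Then $b'-a'\perp a'$, so (iii) and (ii) show that
\begin{equation}\label{e:comb}
(1-\theta)a+\theta\lambda b\ \text{ is admissible for every }\theta>0.
\end{equation}
In particular, all combinations of $a$ and $b$ with positive coefficients are admissible.

We apply this to $v=(e,\,e+e_1,\,e+e_2)$, where $e,e_1,e_2$ are orthogonal with squared lengths $T,s,s$. This family is full, since
$$
d\PP_v=d\PP_{y,s}(x_1)\,d\PP_{y,s}(x_2)\,d\PP_{0,T}(y).
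$$
By (i) and (iii), $e+\theta e_i$ is admissible for $\theta\ge0$. Taking $a=e+e_i$, $b=e$ and $\theta$ slightly larger than $1$ in \eqref{e:comb}, we find that $e-ce_i$ is admissible for some $c>0$. Adjoin $e-ce_i+u$ and use (iii), with base vector $e$, and then (ii). This shows that $e+\theta e_i$ is admissible for $\theta<0$ as well. Finally, $e+2c_1e_1$ and $e+2c_2e_2$ have positive inner product. Taking their midpoint,
\begin{equation}\label{e:all}
e+c_1e_1+c_2e_2\ \text{ is admissible for all }c_1,c_2\in\R.
\end{equation}

\smallskip
\emph{Step 2. Invariance under rotations.}

For an integer $\tau\ge1$, put $\kappa^2=s/(s+\tau)$ and $t=\kappa^2\tau$, so that $t/(1-\kappa^2)=s$. Let $(x_1^\phi,x_2^\phi)$ be obtained by rotating the pair $(x_1-y,x_2-y)$ by the angle $\phi$ and adding back $y$. Rotation preserves $|x_1-y|^2+|x_2-y|^2$, so the computation behind \eqref{e:psi} gives
$$
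\big\langle U_\phi\,\psi_{y,t}^{\otimes2},\,\psi_{y,\tau}^{\otimes2}\big\rangle=\iint F(x_1^\phi,\tau)\,F(x_2^\phi,\tau)\,d\PP_{y,s}(x_1)\,d\PP_{y,s}(x_2).
$$
By \eqref{e:all} and \eqref{e:close}, each angle belongs, for $\tau$ large enough, to the set
$$
\Phi_\tau=\Big\{\phi:\int\big\|U_\phi\,\psi_{y,t}^{\otimes2}-\psi_{y,t}^{\otimes2}\big\|\,d\PP_{0,T}(y)\to0\Big\}.
$$
These countably many sets are Borel subgroups of the circle. One of them has positive measure, and it is then the whole circle by Steinhaus' theorem. We fix this $\tau$, and with it $\kappa$ and $t$. Averaging in $\phi$ and using dominated convergence, we get
$$
\|(1-P)\psi_{y,t}^{\otimes2}\|\to0\quad\text{for $\PP_{0,T}$-most $y$.}
$$

Fix a sequence of points $y$ with this property. It remains to find $V$ with $\beta(y,s,V)\to0$. We translate and rescale so that $y=0$ and $t=1$, and write $\psi=\psi_{0,1}$ and $\PP=\PP_{0,1/(1-\kappa^2)}$. By Lemma \ref{l:stab},
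\begin{equation}\label{e:gauss}
\|\psi-G_q\|\to0
\end{equation}
for some $q$; the sign is correct because $\langle\psi,G_q\rangle>0$. We choose coordinates in which $q=\operatorname{diag}(q_i)$.

\smallskip
\emph{Step 3. We have $\sum_iq_i^2(q_i-\kappa)^2\to0$.}

For a Borel set $A$, define $\psi_A$ like $\psi$ but integrating only over $A$. Let $R$ be a diagonal matrix with nonnegative entries and $\kappa\|R\|^2<1$. By \eqref{e:lap} and $F\le1$,
\begin{equation}\label{e:R}
\langle\psi_A,\psi_A(R\,\cdot)\rangle\le\langle\psi_A,\psi(R\,\cdot)\rangle\le\int_Ae^{\kappa^2(|Rx|^2-|x|^2)/2}\,d\PP(x).
\end{equation}
In particular $\|\psi_A\|^2\le\PP(A)\le1$. We also have
$$
\langle\psi_A,\psi\rangle=\int_AF(\kappa x,1)\,d\PP(x),\qquad\langle\psi_A,G_q\rangle=\int_Ah_q\,d\PP,
$$
where
$$
h_q(x)=(1-\kappa^2)^{-k/4}\det(1-q^2)^{1/4}\exp\Big(\frac\kappa2\sum_i(q_i-\kappa)x_i^2\Big).
$$
By \eqref{e:gauss} these two integrals differ by $o(1)$, uniformly in $A$. Since $\|\psi\|\to1$ and $F\le1$, it follows that
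\begin{equation}\label{e:quadric}
\PP(\R^n)\to1,\qquad\int|h_q-1|\,d\PP\to0.
\end{equation}
Fix a set $A$ with $\PP(A)\to1$ on which $h_q\to1$ uniformly. Then $\|\psi_A-G_q\|\to0$.

Let $\delta>0$ be small, depending on $\kappa$, and let $\sum\delta_i^2\le\delta^2$. The constants below depend only on $\kappa$. Put $a_i=(1-q_i^2)\delta_i$ and $a=\operatorname{diag}(a_i)$. Then
$$
1-(q_i+a_i)^2=(1-q_i^2)\big(1-2q_i\delta_i+O(\delta_i^2)\big).
$$
Therefore $\|q+a\|<1$ and
$$
h_{q+a}(x)=h_q(x)\exp\Big(\frac\kappa2\sum a_ix_i^2-\frac12\sum q_i\delta_i+O(\delta^2)\Big).
$$
We have $\int_Ah_{q+a}\,d\PP=\langle\psi_A,G_{q+a}\rangle\le1$. So \eqref{e:R}, with $R_i^2=1+a_i/\kappa$, yields
\begin{equation}\label{e:upper}
\log\langle\psi_A,\psi_A(R\,\cdot)\rangle\le\frac12\sum q_i\delta_i+C\delta^2+o(1).
\end{equation}

For a lower bound, let $c_\alpha$ be the coefficients of $\psi_A$ in the orthonormal basis. Then
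$$
\langle\psi_A,\psi_A(R\,\cdot)\rangle=\sum_\alpha e^{Z(\alpha)}c_\alpha^2,\qquad Z(\alpha)=\sum_i\alpha_i\log R_i.
$$
The squared coefficients of $G_q$ form a probability distribution on multi-indices, at $\ell^1$-distance $o(1)$ from $(c_\alpha^2)$. Under it the $\alpha_i$ are independent, with generating functions $r\mapsto(1-q_i^2)^{1/2}(1-r^2q_i^2)^{-1/2}$. Their means are $q_i^2/(1-q_i^2)$ and their variances are $2q_i^2/(1-q_i^2)^2$. Hence $Z$ has variance $O(\delta^2)$ and mean
$$
\bar Z=\frac1{2\kappa}\sum q_i^2\delta_i+O(\delta^2).
$$
Apply the inequalities $e^u\ge\min\{e^u,e\}\ge1+u-u^2$ to $u=Z-\bar Z$. The middle function is bounded, so we may pass from one distribution to the other at the cost of $o(1)$. We obtain
$$
\log\langle\psi_A,\psi_A(R\,\cdot)\rangle\ge\frac1{2\kappa}\sum q_i^2\delta_i-C\delta^2-o(1).
$$
Together with \eqref{e:upper}, this gives $\sum\delta_iq_i(q_i-\kappa)\le C\delta^2+o(1)$, uniformly in the choice of the $\delta_i$. So $\limsup\|q(q-\kappa)\|_\HS\le C\delta$, and we let $\delta\to0$.

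\smallskip
\emph{Step 4. Conclusion.}

By Step 3, there is a coordinate projection $L$ with $\|q-\kappa L\|_\HS\to0$. By \eqref{e:GG}, $\|G_q-G_{\kappa L}\|\to0$. So \eqref{e:gauss} and \eqref{e:quadric} hold with $q=\kappa L$. The map $\varphi\mapsto\varphi(L\,\cdot)$ is an orthogonal projection of $\FF$ which fixes $G_{\kappa L}$. Hence, by \eqref{e:R},
$$
1-o(1)=\langle\psi,\psi(L\,\cdot)\rangle\le\int e^{-\kappa^2|x-Lx|^2/2}\,d\PP(x).
$$
Thus $|x-Lx|\to0$ in $\PP$-measure. Finally, if $l$ is the rank of $L$, then
$$
h_{\kappa L}(x)=(1-\kappa^2)^{(l-k)/4}\,e^{-\kappa^2|x-Lx|^2/2},
$$
and \eqref{e:quadric} forces $l=k$ for large $j$. So $V=\ran L$ is the required $k$-plane.
\end{proof}

\subsection{Proof of the stability of Gaussians: Lemma \ref{l:stab}}\label{s:stab}

The case $\delta=0$ is the classical characterization of Gaussians by rotation invariance, see \cite{Kac}. Rotating a tensor square is also central in \cite{Lieb}, and has been used to test whether a quantum state is Gaussian \cite{Gir}. To obtain a constant independent of $n$ we use three copies of $\varphi$ and the spectral gap of Kac's walk on $SO(3)$. The gap is known \cite{CCL,Mas}, and we include its short computation.

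\begin{proof}[Proof of Lemma \ref{l:stab}]
Let $\DD(\varphi)=\|(1-P)(\varphi\otimes\varphi)\|^2$, a smooth function on the unit sphere of $\FF$. Since $P$ commutes with the exchange of the factors,
$$
(1-P)(\varphi\otimes\varphi)=\DD\,\varphi\otimes\varphi+v\otimes\varphi+\varphi\otimes v+w,
$$
with $v\in\varphi^\perp$ and $w\in\varphi^\perp\otimes\varphi^\perp$. Thus $\DD=\DD^2+2\|v\|^2+\|w\|^2$, and the gradient of $\DD$ on the sphere is $4v$.

The group $SO(3)$ acts on $\FF^{\otimes3}$, viewed as a space of functions on $\R^3\otimes\R^n$. Let $P_{12},P_{13},P_{23}$ denote $P$ acting on each pair of factors. They are the averages over the rotations about the three coordinate axes. Put $H=3-P_{12}-P_{13}-P_{23}$.

The irreducible representations of $SO(3)$ are the spaces of spherical harmonics of degree $l\ge0$. On each of them the three operators are rank one projections onto unit zonal harmonics. Their mutual inner products equal $p_l$, the value at $0$ of the Legendre polynomial of degree $l$. So the nonzero eigenvalues of their sum are among $1+2p_l$ and $1-p_l$. For $l\ge1$ we have $-\frac12\le p_l\le\frac38$, and hence $H\ge\frac54$. For $l=0$ we have $H=0$. Therefore $H^2\ge\frac54H$.

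Now $\langle H\varphi^{\otimes3},\varphi^{\otimes3}\rangle=3\DD$, while by orthogonality
$$
\|H\varphi^{\otimes3}\|^2=9\DD^2+12\|v\|^2+3\|w\|^2=3\DD+6\DD^2+6\|v\|^2.
$$
It follows that $\|v\|^2\ge\DD(\frac18-\DD)$. So $\|\nabla\DD\|^2\ge\DD$ wherever $\DD\le\frac1{16}$. Along the downward gradient flow starting at $\varphi$, the function $\DD$ therefore decays exponentially, and $2\sqrt\DD$ decreases at least as fast as the length grows. So the flow converges to a unit vector $\varphi_\infty$ with $\DD(\varphi_\infty)=0$ and $\|\varphi-\varphi_\infty\|\le2\delta$.

The function $\varphi_\infty(\zeta)\varphi_\infty(\zeta')$ is invariant under rotations. On a ball where $\varphi_\infty\ne0$, put $X=\nabla\varphi_\infty/\varphi_\infty$. Differentiating in the angle gives $\zeta'\cdot X(\zeta)=\zeta\cdot X(\zeta')$ for all $\zeta,\zeta'$ in the ball. Hence $X(\zeta)=q\zeta$ for a symmetric matrix $q$. By analyticity $\varphi_\infty$ is a multiple of $e^{q\zeta\cdot\zeta/2}$ everywhere, and so $\varphi_\infty=\pm G_q$.
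\end{proof}

\end{document}
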